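\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}

\def\F{{\mathbb{F}}}
\def\C{{\mathbb{C}}}
\def\E{{\mathbb{E}}}
\def\Mat{{\mathrm{Mat}}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The rank of matrix multiplication and Koszul expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, over every field, the tensor rank of $n\times n$ matrix multiplication is at least $(2+\pi/2-o(1))n^2$, which exceeds $3.57n^2$ for large $n$. The previous bounds were $(3-o(1))n^2$ over $\C$ and over $\F_2$, and $(2.5-o(1))n^2$ over a general field. The proof uses the Koszul complex to measure how much the two input spaces of an algorithm expand under a constant number of diagonal maps. Low rank forces the total expansion to be small, and the structure of matrix multiplication forces it to be large.
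\end{abstract}

\section{Overview}

Throughout, $\F$ is a field and $\Mat_n$ is the space of $n\times n$ matrices over $\F$.

The rank $R(T)$ of a three dimensional tensor $T$ is the least number of rank-one tensors that add up to $T$. This paper concerns the $(n^2,n^2,n^2)$-tensor $M_n$ of matrix multiplication. We have $R(M_n)\le r$ exactly when there are linear forms $a_j,b_j$ on $\Mat_n$ and matrices $C_j$ such that
\begin{equation}\label{eq-decomp}
AB=\sum_{j=1}^r a_j(A)\,b_j(B)\,C_j\qquad\text{for all }A,B\in\Mat_n .
\end{equation}
Thus $R(M_n)$ is the number of multiplications in an optimal bilinear algorithm. Its growth determines the exponent of matrix multiplication (see \cite{BCS97}), which makes $M_n$ the central example in the search for explicit tensors of high rank.

The best known lower bound over a general field is $\frac52n^2-3n$, due to Bl\"aser \cite{Bla99}. Shpilka \cite{Shp03} proved $3n^2-o(n^2)$ over $\F_2$, improving on Bshouty \cite{Bsh89}. Landsberg \cite{Lan14} proved $3n^2-o(n^2)$ over $\C$ by combining the substitution method with the Koszul flattenings of \cite{LO15}. The constant $3$ also appears for $(N,N,N)$-tensors that are designed to have high rank \cite{AFT11} or high border rank \cite{Lov26}. Lovitz \cite{Lov26} shows that linear flattenings stop short of $2N$, so that together with substitution in one factor they cannot pass $3N$, and asks for explicit tensors of larger rank.

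Our result is that matrix multiplication passes this threshold, over all fields.

\begin{thm}\label{thm-main}
For every $\eta>0$ there is $n_0$ such that, for all $n\ge n_0$ and over every field,
$$R(M_n)\ \ge\ \left(2+\frac{\pi}{2}-\eta\right)n^2 .$$
\end{thm}

Our starting point is an argument of Dvir \cite{Dvi25}, who bounds the rank of a tensor built from a dimension expander by extracting a non-expanding subspace from any short decomposition. Matrix multiplication is not a dimension expander. If the rows of $A$ lie in a subspace $W$ and the columns of $B$ lie in $W^\perp$, then $AB=0$. We will measure expansion inside the decomposition instead, and show that these pairs $(W,W^\perp)$ account for essentially every failure to expand.

Multiply vectors in $\F^r$ coordinate by coordinate. A subspace $S\subset\F^r$ is then a space of diagonal maps, and we can ask how much it expands another subspace $P$. We use the following measure, in which $\Lambda S=\bigoplus_a\Lambda^aS$ is the exterior algebra of $S$.

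\begin{define}[Koszul expansion]\label{def-rho}
Let $P,S\subset\F^r$ be subspaces with $\dim S=D\ge1$. Let $\partial$ be the Koszul differential on $\F^r\otimes\Lambda S$,
$$\partial(f\otimes s_1\wedge\dots\wedge s_a)=\sum_{i=1}^a(-1)^{i-1}(s_if)\otimes s_1\wedge\dots\wedge\widehat{s_i}\wedge\dots\wedge s_a .$$
For $0<p<1$ we set
$$\rho_p(P,S)=\sum_{a=0}^{D-1}p^a(1-p)^{D-1-a}\,\dim\partial(P\otimes\Lambda^{a+1}S).$$
We write $K(P,S)$ for the kernel of $\partial$ on $P\otimes\Lambda S$ and call its elements {\em cycles}.
\end{define}

As $p\to0$, the quantity $\rho_p(P,S)$ tends to $\dim\left(\sum_{s\in S}sP\right)$, which is the usual dimension expansion. It is always at most $\dim(P)/p$, and the cycles measure the shortfall.

The forms $a_j$ and $b_j$ in (\ref{eq-decomp}) give two embeddings of $\Mat_n$ in $\F^r$. Using rank-one matrices we find a space $S$ of large constant dimension, and subspaces $Y,Z$ of the two images of dimension nearly $n^2$, such that
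$$\rho_p(Y,S)+\rho_{1-p}(Z,S)\le r .$$
If there were almost no cycles, $p=1/2$ would give a bound close to $4n^2$. To control the cycles, we use the fact that a product of cycles is a cycle. This confines the products of high degree to a small space, whereas the row and column structure of matrices makes them span a large one unless they nearly vanish. After shrinking $S$, it follows that for each $p$ there is a subspace $W$ such that almost all cycles of $Y$ have their rows in $W$ and almost all cycles of $Z$ have their columns in $W^\perp$. Averaging over $p$ eliminates the unknown dimensions of these subspaces and produces the constant $2+\pi/2$.

The elementary properties of $\rho_p$ are in Section~\ref{sec-koszul}. In Section~\ref{sec-mainproof} we deduce Theorem~\ref{thm-main} from a lemma on products of cycles, and in Section~\ref{sec-vanish} we prove that lemma.

\section{Properties of Koszul expansion}\label{sec-koszul}

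Extending the field cannot increase rank, so from now on $\F$ is algebraically closed. None of our constants will depend on $\F$.

Let $S\subset\F^r$ have dimension $D\ge1$. For $e\in S^*$ let $\iota_e$ denote contraction by $e$ on $\Lambda S$. Recall that contractions are antiderivations, that they anticommute, and that $\iota_e^2=0$. If $e\neq0$ then the kernel and the image of $\iota_e$ both equal $\Lambda(\ker e)$.

Let $e_j\in S^*$ be evaluation at coordinate $j$, and write $\iota_j=\iota_{e_j}$ and $H_j=\ker e_j$. The {\em support} of $S$ is the set of $j$ with $e_j\ne0$. An element $y\in\F^r\otimes\Lambda S$ is a tuple $(y(1),\dots,y(r))$ of elements of $\Lambda S$, and
$$(\partial y)(j)=\iota_j\,y(j).$$
Hence $\partial y=0$ if and only if $y(j)\in\Lambda H_j$ for all $j$ in the support. Every $\iota_e$ anticommutes with $\partial$, so both $K(P,S)$ and $\partial(P\otimes\Lambda S)$ are closed under contractions.

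For a vector space $U$ and a graded subspace $E=\bigoplus_aE^a$ of $U\otimes\Lambda S$, define the {\em weighted dimension}
$$|E|_p=\sum_{a=0}^Dp^a(1-p)^{D-a}\dim E^a .$$
We use this notation for the exterior algebra of any finite dimensional space. We have $|U\otimes\Lambda S|_p=\dim U$, and rank-nullity in each degree gives
\begin{equation}\label{eq-rhoK}
p\cdot\rho_p(P,S)=\dim P-|K(P,S)|_p .
\end{equation}

We will compute weighted dimensions from leading terms. Let $S'\subset S$ be a subspace, possibly zero, and let $t_1,\dots,t_d$ be a basis of a complement. For $I\subset[d]$ let $t_I$ be the wedge of the $t_i$, $i\in I$, in increasing order. Each $y\in U\otimes\Lambda S$ has a unique expansion $y=\sum_Iy_I\wedge t_I$ with $y_I\in U\otimes\Lambda S'$. Order the subsets of $[d]$ by the weight $\sum_{i\in I}(2^d+2^{i-1})$. This is a total order, it refines the order by size, and taking complements reverses it. For a graded subspace $E$, put
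$$E_I=\{\,y_I\ :\ y\in E\text{ and }y_J=0\text{ for all }J>I\,\}.$$
This is a graded subspace of $U\otimes\Lambda S'$. The spaces $E_I\wedge t_I$ are the successive quotients of a filtration of $E$, and so
\begin{equation}\label{eq-leading}
|E|_p=\E_{I\sim p}\,|E_I|_p ,
\end{equation}
where $I\sim p$ means that $I$ contains each element of $[d]$ independently with probability $p$.

\begin{lem}\label{lem-shrink}
If $0\neq S'\subset S$ then $K(P,S)_I\subset K(P,S')$ for all $I$. In particular, $|K(P,S)|_p\le|K(P,S')|_p$.
\end{lem}
\begin{proof}
If $y_J=0$ for all $J>I$, then $y_{I\cup\{i\}}=0$ for all $i\notin I$. So the coefficient of $t_I$ in $\partial y$ is $\partial y_I$. This proves the inclusion, and the inequality follows from (\ref{eq-leading}).
\end{proof}

\begin{lem}\label{lem-monotone}
The function $p\mapsto\rho_p(P,S)$ is non-increasing.
\end{lem}
\begin{proof}
Pick $s_0\in S$ that is nonzero at every coordinate in the support of $S$, and let $\bar S=S/\F s_0$. For $j$ in the support, $H_j\to\bar S$ is an isomorphism. An element of $\partial(P\otimes\Lambda S)$ has its $j$-th coordinate in $\Lambda H_j$ for these $j$, and vanishes at the other coordinates. Hence this space maps isomorphically onto a graded subspace $E\subset\F^r\otimes\Lambda\bar S$, and $\rho_p(P,S)=|E|_p$.

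The space $E$ is closed under contraction by $\bar S^*$. Take leading terms with respect to a full basis $t_1,\dots,t_{D-1}$ of $\bar S$. Contracting by the $i$-th dual basis vector shows that $E_I\subset E_{I\setminus\{i\}}$ for $i\in I$. So $\dim E_I$ can only drop when elements are added to $I$, and its expectation (\ref{eq-leading}) is non-increasing in $p$.
\end{proof}

The next lemma is what connects expansion to the length of a decomposition.

\begin{lem}\label{lem-duality}
Suppose that $\sum_js(j)f(j)g(j)=0$ for all $s\in S$, $f\in P$ and $g\in P'$. Then
$$\rho_p(P,S)+\rho_{1-p}(P',S)\le r .$$
\end{lem}
\begin{proof}
Fix a generator $\Omega$ of $\Lambda^DS$. For $j$ in the support, $\iota_j\Omega$ generates $\Lambda^{D-1}H_j$. Define a pairing between $\bigoplus_j\Lambda^aH_j$ and $\bigoplus_j\Lambda^{D-1-a}H_j$, with both sums over the support, by
$$\langle\alpha,\alpha'\rangle=\sum_j\lambda_j,\qquad\text{where }\ \alpha(j)\wedge\alpha'(j)=\lambda_j\,\iota_j\Omega .$$
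This pairing is non-degenerate.

Let $\xi\in\Lambda^{a+1}S$ and $\zeta\in\Lambda^{D-a}S$. The element $\xi\wedge\iota_e\zeta\in\Lambda^DS$ is linear in $e$, so it equals $e(s)\Omega$ for some fixed $s\in S$. Therefore
$$\iota_j\xi\wedge\iota_j\zeta=\iota_j(\xi\wedge\iota_j\zeta)=s(j)\,\iota_j\Omega .$$
For $f\in P$ and $g\in P'$ this gives
$$\langle\partial(f\otimes\xi),\partial(g\otimes\zeta)\rangle=\sum_js(j)f(j)g(j)=0 .$$
It follows that
$$\dim\partial(P\otimes\Lambda^{a+1}S)+\dim\partial(P'\otimes\Lambda^{D-a}S)\le r\binom{D-1}{a}.$$
Multiply by $p^a(1-p)^{D-1-a}$ and sum over $a$.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-mainproof}

Fix a decomposition (\ref{eq-decomp}). We may assume that $r\le4n^2$, since otherwise we are done. The maps $A\mapsto(a_j(A))_j$ and $B\mapsto(b_j(B))_j$ are injective. A space of matrices denoted by the letter $Y$ is identified with its image in $\F^r$ under the first map, and one denoted by $Z$ with its image under the second.

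An element of $Y\otimes\Lambda S$ or $Z\otimes\Lambda S$ can thus be read in two ways: as a matrix with entries in $\Lambda S$, or as an $r$-tuple of elements of $\Lambda S$. We write $y\wedge z\in\Mat_n\otimes\Lambda S$ for the product of two such matrices. By (\ref{eq-decomp}) and bilinearity,
\begin{equation}\label{eq-product}
y\wedge z=\sum_{j=1}^rC_j\otimes\big(y(j)\wedge z(j)\big).
\end{equation}
The following lemma is proved in Section~\ref{sec-vanish}.

\begin{lem}\label{lem-vanish}
For every $0<\eps<1$ and integer $\ell\ge1$ there is an integer $D=D(\eps,\ell)>\ell$ with the following property. Let $n\ge1/\eps$, consider a decomposition (\ref{eq-decomp}) with $r\le4n^2$, and let $Y,Z\subset\Mat_n$ be subspaces. Let $S\subset\F^r$ have dimension $D$, and suppose that the $C_j$ with $j$ outside the support of $S$ span a space of dimension at most $\eps^2n^2/4$.

Then there are subspaces $Y'\subset Y$ and $Z'\subset Z$ of codimension at most $2\eps n^2$, and a subspace $S'\subset S$ of dimension $\ell$, such that for all $y\in K(Y',S)$ and $z\in K(Z',S)$, the image of $y\wedge z$ in $\Mat_n\otimes\Lambda(S/S')$ is zero in the top degree $D-\ell$.
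\end{lem}

Fix an integer $L\ge2$, which will tend to infinity at the end. Set
$$\eps=L^{-3},\qquad m=2L^4,\qquad p_h=h/L\quad(0\le h\le L).$$
Let $D_m=1$ and $D_i=D(\eps,D_{i+1})$ for $i=m-1,\dots,0$. These numbers depend only on $L$. We take $n$ so large that
$$n\ge1/\eps,\qquad D_0\le n/6,\qquad D_0\le\eps^2n^2/4,$$
and put $N=n(n-D_0)\ge\frac56n^2$.

The first step is to choose the diagonal maps.

\begin{claim}\label{cla-multipliers}
There are subspaces $S_0\subset\F^r$ of dimension $D_0$ and $V\subset\F^n$ of dimension $n-D_0$ such that:
\begin{enumerate}
\item For every nonzero $s\in S_0$, the $C_j$ with $s(j)=0$ span a space of dimension less than $D_0$.
\item If the columns of $A$ lie in $V$, then $\sum_js(j)a_j(A)b_j(B)=0$ for all $s\in S_0$ and all $B$.
\end{enumerate}
\end{claim}
\begin{proof}
For vectors $u_i,v_i\in\F^n$, $i\in[D_0]$, define $s_i\in\F^r$ by $s_i(j)=u_i^TC_jv_i$. Let $J$ be a set of $D_0$ indices for which the $C_j$ are linearly independent. Such sets exist because the $C_j$ span $\Mat_n$. The determinant of $(s_i(j))_{i\in[D_0],j\in J}$ is a nonzero polynomial in the $u_i,v_i$, as we see by choosing standard basis vectors that pick out a nonzero minor. Since $\F$ is infinite, we can make all these determinants nonzero at once. The $s_i$ are then independent, and their span $S_0$ satisfies the first item.

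Choose $V$ inside the common kernel of the $u_i^T$. If the columns of $A$ lie in $V$, then (\ref{eq-decomp}) gives $\sum_js_i(j)a_j(A)b_j(B)=u_i^TABv_i=0$.
\end{proof}

Let $Y$ be the space of matrices whose columns lie in $V$, and let $Z$ be the space of matrices whose last $D_0$ columns are zero. For a subspace $W\subset\F^n$ define
$$Y[W]=\{A\in Y:\text{the rows of $A$ lie in }W\},$$
$$Z[W]=\{B\in Z:\text{the columns of $B$ lie in }W\}.$$
Both spaces have dimension $N\dim(W)/n$. We write $W^\perp$ for the annihilator of $W$ under the standard bilinear form.

By the first item of Claim~\ref{cla-multipliers}, every nonzero subspace of $S_0$ satisfies the support condition in Lemma~\ref{lem-vanish}. Applying that lemma $m$ times, always with these same $Y$ and $Z$, we obtain a chain
$$S_0\supset S_1\supset\dots\supset S_m,\qquad\dim S_i=D_i .$$
Consider the sums
$$\sum_{h=1}^{L-1}\Big(|K(Y,S_i)|_{p_h}+|K(Z,S_i)|_{1-p_h}\Big),\qquad 0\le i\le m .$$
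They lie between $0$ and $2Ln^2$, and by Lemma~\ref{lem-shrink} every term is non-decreasing in $i$. So at some step the sum grows by at most $2Ln^2/m=\eps n^2$. Call the two spaces at this step $S\supset S'$, and let $Y',Z'$ be the subspaces that Lemma~\ref{lem-vanish} provided there. For each $p\in\{p_1,\dots,p_{L-1}\}$ we have
\begin{equation}\label{eq-stable}
|K(Y,S)|_p+|K(Z,S)|_{1-p}\ \ge\ |K(Y,S')|_p+|K(Z,S')|_{1-p}-\eps n^2 .
\end{equation}

We can now show that the cycles of $Y$ and of $Z$ live on orthogonal subspaces.

\begin{claim}\label{cla-split}
For each $h\in[L-1]$ there is a subspace $W_h\subset\F^n$ such that, with $p=p_h$,
\begin{align*}
|K(Y,S')|_p-|K(Y[W_h],S')|_p&\le5\eps n^2,\\
|K(Z,S')|_{1-p}-|K(Z[W_h^\perp],S')|_{1-p}&\le5\eps n^2 .
\end{align*}
\end{claim}
\begin{proof}
Let $E=K(Y',S)$ and $E'=K(Z',S)$. Choose a basis $s_1,\dots,s_\ell$ of $S'$, extend it by $t_1,\dots,t_d$ to a basis of $S$, and form the spaces $E_I$ and $E'_I$ as in Section~\ref{sec-koszul}. An element of one of these spaces has the form $\sum_{G\subset[\ell]}A_G\otimes s_G$. We call the matrices $A_G$ its coefficients.

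Fix $I\subset[d]$. Let $A$ be a coefficient of an element of $E_I$, and let $B$ be a coefficient of an element of $E'_{I^c}$. We first show that
\begin{equation}\label{eq-ABzero}
AB=0 .
\end{equation}
Take $y\in E$ such that $y_J=0$ for $J>I$ and $A$ is the coefficient of $s_G$ in $y_I$. Contract $y$ by the dual basis vectors $s_i^*$, $i\in G$. The result is still in $E$, and its image modulo $S'$ has the form
$$\pm A\otimes t_I+\sum_{J<I}A^{(J)}\otimes t_J .$$
In the same way, $E'$ has an element whose image is $\pm B\otimes t_{I^c}+\sum_{J<I^c}B^{(J)}\otimes t_J$. The top degree part of the product of these two images involves only pairs $(J,J^c)$ with $J\le I$ and $J^c\le I^c$. Complementation reverses the order, so $J=I$ is the only such set. The top degree part is therefore $\pm AB\otimes t_{[d]}$, and it vanishes by Lemma~\ref{lem-vanish}.

Let $W(I)$ be the span of the rows of all coefficients of all elements of $E_I$. By (\ref{eq-ABzero}) and Lemma~\ref{lem-shrink},
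$$E_I\subset K(Y[W(I)],S')\qquad\text{and}\qquad E'_{I^c}\subset K(Z[W(I)^\perp],S').$$
If $I\sim p$ then $I^c\sim1-p$. So (\ref{eq-leading}) gives a set $I$ for which $W_h=W(I)$ satisfies
$$|K(Y[W_h],S')|_p+|K(Z[W_h^\perp],S')|_{1-p}\ \ge\ |E|_p+|E'|_{1-p}.$$
The quotient $K(Y,S)/E$ embeds in $(Y/Y')\otimes\Lambda S$, so $|E|_p\ge|K(Y,S)|_p-2\eps n^2$. The analogous bound holds for $E'$. Together with (\ref{eq-stable}), this shows that the two differences in the claim add up to at most $5\eps n^2$. Both are non-negative, so the claim follows.
\end{proof}

From here on we use only $S'$, and we drop it from the notation. By the second item of Claim~\ref{cla-multipliers} and Lemma~\ref{lem-duality},
\begin{equation}\label{eq-budget}
\rho_p(Y)+\rho_{1-p}(Z)\le r\qquad\text{for all }0<p<1 .
\end{equation}
For $h\in[L-1]$ put
$$\beta_h=\frac{\dim W_h}{n},\qquad c_h=\frac1{p_h}-\frac1{p_{h+1}}=\frac1{Lp_h^2}\cdot\frac{h}{h+1}.$$

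\begin{claim}\label{cla-eachi}
For every $i\in[L-1]$,
$$\frac rN\ \ge\ 2+\sum_{h=i}^{L-1}(1-\beta_h)c_h+\sum_{h=1}^{i}\beta_hc_{L-h}-\frac{25}{L}.$$
\end{claim}
\begin{proof}
Let $\delta=6\eps$, so that $5\eps n^2\le\delta N$. For any subspace $W$, the quotient $K(Y[W])/K(Y[W\cap W_h])$ embeds in $K(Y)/K(Y[W_h])$. By Claim~\ref{cla-split} and (\ref{eq-rhoK}),
\begin{equation}\label{eq-peel}
\rho_{p_h}(Y[W])\ \ge\ \rho_{p_h}(Y[W\cap W_h])+\frac{N}{p_h}\left(\frac{\dim W-\dim(W\cap W_h)}{n}-\delta\right).
\end{equation}
Let $\gamma_{i-1}=1$ and, for $h\ge i$, let $\gamma_h=\dim(W_i\cap\dots\cap W_h)/n\le\beta_h$. Starting from $W=\F^n$, apply (\ref{eq-peel}) for $h=i,\dots,L-1$. Between applications, use Lemma~\ref{lem-monotone} to pass from $p_h$ to $p_{h+1}$, and at the end discard the remaining non-negative term. Summation by parts gives
\begin{align*}
\frac{\rho_{p_i}(Y)}{N}&\ge\sum_{h=i}^{L-1}\frac{\gamma_{h-1}-\gamma_h}{p_h}-L^2\delta
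\ =\ 1+\sum_{h=i}^{L-1}(1-\gamma_h)c_h-\gamma_{L-1}-L^2\delta\\
&\ge1+\sum_{h=i}^{L-1}(1-\beta_h)c_h-\beta_{L-1}-L^2\delta .
\end{align*}
Inequality (\ref{eq-peel}) also holds for $Z$, with $W_h^\perp$ in place of $W_h$ and $1-p_h=p_{L-h}$ in place of $p_h$. Using it for $h=i,i-1,\dots,1$ we get
$$\frac{\rho_{1-p_i}(Z)}{N}\ \ge\ 1+\sum_{h=1}^{i}\beta_hc_{L-h}-(1-\beta_1)-L^2\delta .$$

It remains to bound the two end terms. Inequality (\ref{eq-peel}) with $h=1$ and $W=\F^n$, together with (\ref{eq-budget}), gives $NL(1-\beta_1-\delta)\le r\le5N$. So $1-\beta_1\le5/L+\delta$. The version for $Z$ with $h=L-1$ gives $\beta_{L-1}\le5/L+\delta$. Now add the two estimates and apply (\ref{eq-budget}). The total error is at most $10/L+2(L^2+1)\delta\le25/L$.
\end{proof}

We finish by averaging over $i$, with weights chosen so that the $\beta_h$ drop out. Let
$$g(x)=\frac1{x^2+(1-x)^2}.$$
The function $x^2g(x)$ increases from $0$ to $1$ on $[0,1]$, and $1-x^2g(x)=(1-x)^2g(x)$. Choose $i\in[L-1]$ at random with $\Pr[i\le h]=p_h^2g(p_h)$ for $h\le L-2$. Then, for all $h\in[L-1]$,
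$$\Pr[i\le h]\ge p_h^2\,g(p_h),\qquad\Pr[i\ge h]\ge(1-p_h)^2g(p_h).$$
Take expectations in Claim~\ref{cla-eachi}. The coefficients of $1-\beta_h$ and of $\beta_h$ are at least
$$\frac{g(p_h)}{L}\cdot\frac{h}{h+1}\qquad\text{and}\qquad\frac{g(p_h)}{L}\cdot\frac{L-h}{L-h+1},$$
respectively. Since $g\le2$, both are at least $\frac{g(p_h)}{L}-\frac2L\left(\frac1{h+1}+\frac1{L-h+1}\right)$. Hence
$$\frac rN\ \ge\ 2+\frac1L\sum_{h=1}^{L-1}g(h/L)-\frac{25+4\ln L}{L}.$$
As $L\to\infty$, the right hand side tends to
$$2+\int_0^1\frac{dx}{x^2+(1-x)^2}=2+\Big[\arctan(2x-1)\Big]_0^1=2+\frac\pi2 .$$
For each fixed $L$ we have $N/n^2\to1$ as $n\to\infty$. Theorem~\ref{thm-main} follows.

\section{Constructing the subspace $S'$}\label{sec-vanish}

We now prove Lemma~\ref{lem-vanish}. The entries of products of cycles will be viewed as alternating $\ell$-forms on $S$, and we need an $\ell$-dimensional subspace on which all of them vanish. We show that these forms generate a small ideal, and that forms without such a subspace must generate a large one.

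Let $\kappa=\eps^2/16$. Choose an integer $b$ with $(1-\kappa^\ell)^b<1/2$, and set
$$D=b\ell+b\binom{b\ell}{\ell-1},\qquad k=\lceil\eps n\rceil\le2\eps n .$$

We first define $Y'$ and $Z'$. For a row vector $\phi\in\F^n$ and a matrix $y\in K(Y,S)$, the product $\phi y$ is a row vector with entries in $\Lambda S$. Start with $K_0=K(Y,S)$. For $i=1,\dots,k$, choose $\phi_i$ so that $\phi_iK_{i-1}$ has the largest possible dimension, and put
$$Q_i=\phi_iK_{i-1},\qquad K_i=\{y\in K_{i-1}:\phi_iy=0\}.$$
All these spaces are graded. The next claim is the classical observation of Flanders \cite{Fla62} on an element of maximal rank in a space of linear maps.

\begin{claim}\label{cla-nested}
For every $\phi$ we have $\phi K_i\subset Q_i$. In particular, $Q_1\supset\dots\supset Q_k$, and every row of every element of $K_k$ lies in $Q_k$.
\end{claim}
\begin{proof}
Suppose that $y\in K_i$ and $\phi y\notin Q_i$. Take $y_1,\dots,y_q\in K_{i-1}$ that $\phi_i$ maps to a basis of $Q_i$. The vectors
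$$(\phi_i+\tau\phi)y_1,\ \dots,\ (\phi_i+\tau\phi)y_q,\ \phi y$$
are independent for $\tau=0$, and hence for some $\tau\ne0$. Since $(\phi_i+\tau\phi)y=\tau\phi y$, the space $(\phi_i+\tau\phi)K_{i-1}$ has dimension greater than $q$. This contradicts the choice of $\phi_i$.
\end{proof}

Let $Y'=\{A\in Y:\phi_1A=\dots=\phi_kA=0\}$. Its codimension in $Y$ is at most $kn\le2\eps n^2$, and $K(Y',S)=K_k$. Carry out the same construction on $K(Z,S)$, multiplying on the right by column vectors. This gives vectors $\psi_i$, spaces $K'_i$ and $Q'_i$, and a subspace $Z'$.

Fix a generator $\Omega$ of $\Lambda^DS$. We identify $\omega\in\Lambda^{D-\ell}S$ with the alternating $\ell$-form on $S$ given by
$$\omega\wedge s_1\wedge\dots\wedge s_\ell=\omega(s_1,\dots,s_\ell)\,\Omega .$$
This form vanishes on an $\ell$-dimensional subspace $S'$ exactly when $\omega$ maps to zero in $\Lambda^{D-\ell}(S/S')$.

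Let $\mathcal J\subset\Lambda^{D-\ell}S$ be the span of all row-by-column products $q\wedge q'$, where $q\in Q_k$ and $q'\in Q'_k$ are homogeneous and their degrees add up to $D-\ell$. Let $y\in K(Y',S)$ and $z\in K(Z',S)$. By Claim~\ref{cla-nested}, the degree $D-\ell$ part of each entry of $y\wedge z$ lies in $\mathcal J$. So it suffices to find an $\ell$-dimensional subspace on which all forms in $\mathcal J$ vanish.

For a subspace $T\subset S$, let $\mathcal I(T)$ be the ideal of $\Lambda T^*$ generated by the restrictions to $T$ of the forms in $\mathcal J$.

\begin{claim}\label{cla-small}
For every $T\subset S$ we have $|\mathcal I(T)|_\kappa\le1/2$.
\end{claim}
\begin{proof}
Consider the graded subspace
$$\mathcal M=\sum_{j:\,e_j\ne0}C_j\otimes\big(e_j|_T\wedge\Lambda T^*\big)+\sum_{j:\,e_j=0}C_j\otimes\Lambda T^*$$
of $\Mat_n\otimes\Lambda T^*$. It is closed under right multiplication by $\Lambda T^*$. For $e\in T^*$, the weighted dimension $|e\wedge\Lambda T^*|_\kappa$ equals $\kappa$ if $e\ne0$, and is zero otherwise. By our assumptions on $r$ and on the support of $S$,
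\begin{equation}\label{eq-Msmall}
|\mathcal M|_\kappa\le\kappa r+\frac{\eps^2n^2}4\le\frac{\eps^2n^2}2\le\frac{k^2}2 .
\end{equation}

Let $y\in K(Y,S)$ and $z\in K(Z,S)$ be homogeneous, with degrees adding up to $D-\ell$. If $e_j\ne0$ then $y(j)\wedge z(j)\in\Lambda H_j$. Since $\dim H_j<D$, this form vanishes whenever all $\ell$ of its arguments lie in $H_j$, and so it is divisible by $e_j$. By (\ref{eq-product}), the restriction of $y\wedge z$ to $T$ therefore belongs to $\mathcal M$.

Order the pairs $(i,i')\in[k]^2$ lexicographically. Let $\mathcal M_{i,i'}$ consist of those $X\in\mathcal M$ with $\phi_hX\psi_{h'}=0$ for all $(h,h')<(i,i')$. The map $X\mapsto\phi_iX\psi_{i'}$ on $\mathcal M_{i,i'}$ preserves degrees. Its kernel is the next space in the sequence, if there is one, and its image is a right ideal of $\Lambda T^*$.

We claim that this image contains $\mathcal I(T)$. Let $q\wedge q'$ be one of the products spanning $\mathcal J$. As $Q_k\subset Q_i$ and $Q'_k\subset Q'_{i'}$, we can write $q=\phi_iy$ and $q'=z\psi_{i'}$ with homogeneous $y\in K_{i-1}$ and $z\in K'_{i'-1}$. We have $\phi_hy=0$ for $h<i$ and $z\psi_{h'}=0$ for $h'<i'$. So the restriction of $y\wedge z$ to $T$ lies in $\mathcal M_{i,i'}$, and it is mapped to the restriction of $q\wedge q'$. These restrictions are homogeneous, so they generate $\mathcal I(T)$ as a right ideal.

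Summing over the $k^2$ pairs gives $|\mathcal M|_\kappa\ge k^2|\mathcal I(T)|_\kappa$. Now apply (\ref{eq-Msmall}).
\end{proof}

\begin{claim}\label{cla-large}
Suppose that on every $\ell$-dimensional subspace of $S$ some form in $\mathcal J$ is nonzero. Then $|\mathcal I(T)|_\kappa>1/2$ for some $T\subset S$.
\end{claim}
\begin{proof}
We choose independent vectors $w_1,\dots,w_{b\ell}\in S$ one at a time. Divide the indices into consecutive blocks $G_1,\dots,G_b$ of size $\ell$. When block $G_i$ is complete, pick a form $\omega_i\in\mathcal J$ that is nonzero on the span of its vectors. From then on, require each new vector $w$ to satisfy
$$\omega_i(w_{j_1},\dots,w_{j_{\ell-1}},w)=0$$
for every choice of $\ell-1$ earlier vectors. At any time this amounts to at most $b\binom{b\ell}{\ell-1}$ linear conditions. Their solutions form a space of dimension at least $b\ell$, so a new independent vector is always available.

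Let $T$ be the span of the $w_j$, and let $t_1,\dots,t_{b\ell}$ be the dual basis of $T^*$. By construction, $\omega_i|_T$ involves only monomials $t_I$ with $I\subset G_1\cup\dots\cup G_i$, and its coefficient at $t_{G_i}$ is nonzero. In the order of Section~\ref{sec-koszul}, its leading monomial is therefore $t_{G_i}$. That order is defined by additive weights, so for any $I\supset G_i$ the element $\omega_i|_T\wedge t_{I\setminus G_i}$ of $\mathcal I(T)$ has leading monomial $t_I$. By (\ref{eq-leading}),
$$|\mathcal I(T)|_\kappa\ \ge\ \Pr_{I\sim\kappa}\big[\,I\supset G_i\text{ for some }i\,\big]\ =\ 1-(1-\kappa^\ell)^b\ >\ \frac12 ,$$
as claimed.
\end{proof}

Claims~\ref{cla-small} and~\ref{cla-large} together give an $\ell$-dimensional subspace $S'$ on which all of $\mathcal J$ vanishes. This proves Lemma~\ref{lem-vanish}.

\paragraph{Limits of the argument:} The constant $D_0$ comes from iterating the function $D(\eps,\cdot)$, in the manner of the strong regularity lemma \cite{AFKS00}. As a result, the $o(1)$ term decays very slowly, and the theorem says nothing new about small matrices. The proof does not apply to border rank, because Lemma~\ref{lem-duality} relies on the exact vanishing in Claim~\ref{cla-multipliers}. Finally, if every $\beta_h$ were $0$ or $1$, with a single transition between the two values, Claim~\ref{cla-eachi} would give $(4-o(1))n^2$. We do not know whether the loss caused by intermediate dimensions can be avoided.

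\begin{thebibliography}{AFKS00}

\bibitem[AFKS00]{AFKS00}
N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy.
Efficient testing of large graphs.
{\em Combinatorica}, 20(4):451--476, 2000.

\bibitem[AFT11]{AFT11}
B.~Alexeev, M.~A. Forbes and J.~Tsimerman.
Tensor rank: some lower and upper bounds.
In {\em Proc.\ 26th IEEE Conference on Computational Complexity}, pages 283--291, 2011.

\bibitem[BCS97]{BCS97}
P.~B\"urgisser, M.~Clausen and M.~A. Shokrollahi.
{\em Algebraic Complexity Theory}. Springer, 1997.

\bibitem[Bl\"a99]{Bla99}
M.~Bl\"aser.
A $\frac52n^2$-lower bound for the rank of $n\times n$-matrix multiplication over arbitrary fields.
In {\em Proc.\ 40th IEEE Symposium on Foundations of Computer Science}, pages 45--50, 1999.

\bibitem[Bsh89]{Bsh89}
N.~H. Bshouty.
A lower bound for matrix multiplication.
{\em SIAM J. Comput.}, 18(4):759--765, 1989.

\bibitem[Dvi25]{Dvi25}
Z.~Dvir.
Tensor rank and dimension expanders.
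arXiv preprint, November 2025.

\bibitem[Fla62]{Fla62}
H.~Flanders.
On spaces of linear transformations with bounded rank.
{\em J. London Math. Soc.}, 37:10--16, 1962.

\bibitem[Lan14]{Lan14}
J.~M. Landsberg.
New lower bounds for the rank of matrix multiplication.
{\em SIAM J. Comput.}, 43(1):144--149, 2014.

\bibitem[LO15]{LO15}
J.~M. Landsberg and G.~Ottaviani.
New lower bounds for the border rank of matrix multiplication.
{\em Theory of Computing}, 11:285--298, 2015.

\bibitem[Lov26]{Lov26}
B.~Lovitz.
Explicit tensors beyond the linear flattening barrier.
arXiv:2610.08504, 2026.

\bibitem[Shp03]{Shp03}
A.~Shpilka.
Lower bounds for matrix product.
{\em SIAM J. Comput.}, 32(5):1185--1200, 2003.

\end{thebibliography}

\end{document}
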